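\documentclass[12pt]{article}
\usepackage[margin=24truemm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ev}{\mathrm{ev}}
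\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\res}{res}

\begin{document}

\begin{center}
\textbf{On Flach classes for unitary Shimura varieties and their applications to the Fontaine--Mazur conjecture in some non-semisimple cases}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
In this paper, we construct extensions of $\rho$ by $\rho(1)$ in the \'etale cohomology of algebraic varieties and compute their monodromy. Here $\rho$ is the Galois representation of a conjugate self-dual automorphic representation of $\GL_n$, for any odd $n$. The extensions measure the failure of the Hecke algebra to act semisimply, in the derived category, on the cohomology of the canonical $\mathbb{G}_m$-torsor over a compact unitary Shimura variety. They are higher rank analogues of the classes which Flach and Mildenhall obtained from modular units. As an application, we prove non-semisimple cases of the Fontaine--Mazur conjecture in arbitrarily large dimension. Suppose that $\rho$ is strongly irreducible and satisfies a mild condition at $p$. Then a polarized extension of $\rho$ by $\rho(1)$ comes from geometry if it ramifies only at good places prime to $p$ where Frobenius has distinct eigenvalues. This applies to the even symmetric powers of non-CM Hilbert modular forms of regular weight, for all $p$.
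\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

Fix a prime $p$, put $\Lambda:=\overline{\Q}_p$, and choose $\iota:\Lambda\cong\mathbb{C}$. For a number field $L$, there are two natural classes of finite-dimensional continuous representations of $G_L$ over $\Lambda$.

\medskip

Galois side: those which are ramified at only finitely many places and are de Rham above $p$.

\medskip

Geometric side: the subquotients of sums of groups $H^i(V_{\overline L},Z_{\overline L};\Lambda)(j)$, where $Z\subset V$ is a pair of varieties over $L$. We say that these \emph{come from geometry}.

\medskip

The second class is contained in the first. Fontaine and Mazur \cite{FM} conjectured that the two classes have the same irreducible objects, and the main way to prove this is to prove automorphy. In rank two, Matsumoto \cite{Mat} adapted Pan's classicality theorem to compact unitary Shimura varieties. He obtained automorphy lifting in all regular weights when the $p$-adic completions are $\Q_p$ or $\Q_{p^2}$, under residual hypotheses. Jiang \cite{Jia1,Jia2} has since proved the classicality theorem for Hilbert modular varieties in any degree. See \cite{Tho2,DT} for other recent progress.

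The two classes are expected to agree without any irreducibility assumption (cf.\ \cite[Conjecture 5.3]{BK} and \cite{FPR}). An automorphic representation only determines a semisimple Galois representation. Thus the following part of the conjecture remains open even when automorphy is known.

\medskip

(*) \ Let $\rho_1,\rho_2$ be automorphic Galois representations. Show that an extension of $\rho_1$ by $\rho_2$ which lies on the Galois side comes from geometry.

\medskip

When $\rho_1=\rho_2=\rho$, such extensions should split. For polarized extensions this was proved by patching in \cite{NT1,Tho1}. By Poitou--Tate duality, that vanishing theorem produces an \emph{infinite-dimensional} space of extensions of $\rho$ by $\rho(1)$. The duality argument gives no varieties in which to find them. This is the case of (*) which we study.

In rank one it is Kummer theory. For an elliptic curve over $\Q$, extensions of this kind were constructed from modular units by Flach \cite{Fla} and Mildenhall \cite{Mil}. Their construction was developed by Langer--Saito \cite{LS}, and in higher weight by Weston \cite{Wes}. Still in rank two, H.~Wang \cite{Wan} gave a Flach system on products of Shimura curves without modular units, Loeffler--Zerbes \cite{LZ} obtained adjoint classes from Hilbert modular surfaces, and Urban \cite{Urb} built Galois cohomology classes from congruence modules. We do not know an earlier geometric construction for the adjoint representation in general rank.

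\subsection{Main results}

Let $F$ be an imaginary CM field with maximal totally real subfield $F^+$. Let $\pi$ be a conjugate self-dual regular algebraic cuspidal automorphic representation of $\GL_n(\mathbb{A}_F)$, and put $\rho:=r_\iota(\pi)$. The polarization extends $\ad\rho=\End(\rho)$ to a representation of $G_{F^+}$ (see \S1.5). A class in
\[
H^1(F^+,\ad\rho(1))\subset H^1(F,\ad\rho(1))=\Ext^1_{G_F}(\rho,\rho(1))
\]
is called a \emph{polarized extension}. We write $H^1_g$ for the subspace of classes on the Galois side. If $w\nmid p$ and $\rho$ is unramified at $w$, a class $x$ has a monodromy operator $N_w(x)\in\End(\rho)$, which commutes with $\rho(\Frob_w)$.

We assume the following conditions on $\pi$.

\medskip

1 \ $n\ge3$ is odd.

2 \ $\rho$ is strongly irreducible, i.e., irreducible on every open subgroup of $G_F$.

3 \ For each $w\mid p$, either $\rho|_{G_{F_w}}$ is potentially crystalline or $\pi_w$ is square integrable.

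\begin{thm}[Fontaine--Mazur conjecture for extensions]\label{main}
Let $x\in H^1_g(F^+,\ad\rho(1))$. Assume that every finite place $w$ of $F$ satisfies one of the following conditions.

(a) \ $x|_{G_{F_w}}\in H^1_f(F_w,\ad\rho(1))$.

(b) \ $w\nmid p$, $\rho$ is unramified at $w$, and $N_w(x)$ is a polynomial in $\rho(\Frob_w)$.

Then the extension $0\to\rho(1)\to\cE_x\to\rho\to0$ defined by $x$ comes from geometry.
\end{thm}

The condition on $N_w(x)$ in (b) is automatic when $\rho(\Frob_w)$ has distinct eigenvalues. Such places have positive density. They have density one if the projective image of $\rho$ has connected Zariski closure. The next theorem shows that there are many classes to which Theorem \ref{main} applies.

\begin{thm}[Flach classes]\label{flach}
Let $w\nmid p$ be a place of $F$, split over $F^+$, at which $\rho$ is unramified. Let $A\in\Lambda[\rho(\Frob_w)]$. There is a unique class $c_{w,A}\in H^1_g(F^+,\ad\rho(1))$ which lies in $H^1_f$ at all places other than $w,w^c$ and satisfies $N_w(c_{w,A})=A$. It comes from geometry.
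\end{thm}

The existence of $c_{w,A}$ as a Galois cohomology class follows from \cite{Tho1}. The new assertion is its geometric origin.

\begin{cor}[Symmetric powers]\label{sym}
Let $\sigma$ be a non-CM regular algebraic cuspidal automorphic representation of $\GL_2(\mathbb{A}_{F^+})$, and let $r:=r_\iota(\sigma)$. For $j\ge1$, put
\[
V_j:=\Sym^{2j}r\otimes(\det r)^{-j}\otimes\delta_{F/F^+}^{\,j+1}.
\]
Let $\Sigma$ be a finite set of places $v\nmid p$ of $F^+$ at which $r$ is unramified. Assume that for each place $w$ of $F$ above $\Sigma$, the ratio of the eigenvalues of $r(\Frob_w)$ is not a root of unity of order at most $j+1$. Then every class in $H^1(F^+,V_j(1))$ which lies in $H^1_f$ outside $\Sigma$ comes from geometry.
\end{cor}

For example, let $E/\Q$ be a non-CM elliptic curve, let $j$ be odd, and let $\Sigma\not\ni p$ be a finite set of good ordinary primes. The Selmer group of $(\Sym^{2j}V_pE)(1-j)$, relaxed at $\Sigma$, has dimension $|\Sigma|$. All of its classes come from geometry. The case $j=1$ is the one treated by Flach and Mildenhall.

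\begin{rem}
(1) \ We make no assumption on the residual representation, on the size of $p$, or on the local components of $\pi$ away from $p$. Condition 2 holds if $\pi$ is a twist of the Steinberg representation at one place. Corollary \ref{sym} applies in particular to the non-CM representations over totally real fields whose automorphy is proved in \cite{Mat,Jia2}.

(2) \ We solve (*) for the pair $(\rho,\rho(1))$ only in part. We do not treat non-polarized extensions, or classes outside $H^1_f$ at $p$ or at a ramified place of $\pi$. We also do not reach monodromy operators which are not polynomials in Frobenius. Our extensions lie in the cohomology of pairs of varieties, and we do not show that they come from higher Chow groups. The parity of $n$ is needed in order to quote Theorem \ref{shin}.
\end{rem}

\subsection{Strategy of proof}

We first recall the modular curve case. Flach's class at a prime $q$ is made from the Hecke correspondence $T_q$ and the unit $\Delta(qz)/\Delta(z)$ on it. Modulo $q$, the correspondence is the sum of Frobenius and its transpose. The unit has different valuations on these two components, so the monodromy of the class is a multiple of their difference.

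A compact Shimura variety has no non-constant units. However, $\Delta$ serves only to express an isomorphism $\phi:p_1^*\omega\cong p_2^*\omega$ as a function, where $p_1,p_2$ are the two projections from the correspondence. Such an isomorphism exists on every Shimura variety $X$. We take $\omega$ to be the canonical bundle and use that $p_1,p_2$ are \'etale.

To make use of $\phi$, we let the Hecke algebra act on the $\mathbb{G}_m$-torsor $P\to X$ of $\omega$. Suppose that the $\pi$-part $H$ of the cohomology of $X$ lies in the middle degree $d$. Then the $\pi$-part of $R\Gamma(P)$ has two cohomology groups, namely $H$ in degree $d$ and $H(-1)$ in degree $d+1$. A Hecke operator $T$ acts on both by the same scalar $a(T)$. In the derived category of Galois representations, the difference is therefore an element
\[
c(T):=T-a(T)\in\Ext^1_{G_F}(H(-1),H).
\]
This is our class. It comes from geometry because it is the cohomology of the cone of a correspondence.

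The main work is to compute $c(T)$ locally. Suppose that $T$ is a spherical operator at $w$, regarded as a symmetric function of $x_1,\dots,x_n$. We prove the following derivative of the Eichler--Shimura relation:
\[
N_w(c(T))=\pm\Big(n\,x_1\frac{\partial T}{\partial x_1}-\sum_{i=1}^n x_i\frac{\partial T}{\partial x_i}\Big)\Big|_{x_1=\rho(\Frob_w)} .
\]
For degree reasons, the monodromy depends only on the valuations of $\phi$ at the generic points of the special fibre. There we can compute with Serre--Tate coordinates. At the other places $T$ extends to an \'etale correspondence of integral models, and we show that $c(T)$ lies in $H^1_f$. At places of bad reduction this uses the results of Taylor--Yoshida on the cohomology of strata.

Finally, let $x$ be as in Theorem \ref{main}. We subtract a combination of the classes $c(T)$ with the same monodromy. The difference lies in $H^1_f(F^+,\ad\rho(1))$, which vanishes by \cite{Tho1}.

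The point of view that derived Hecke actions should reflect the motivic cohomology of the adjoint motive is due to Venkatesh \cite{Ven}.

\subsection{Organization of this paper}

Section 2 contains general facts on representations coming from geometry and on cones of correspondences. Section 3 collects the results on unitary Shimura varieties which we quote. In Section 4 we construct the classes and compute their localizations. In Section 5 we prove the results of \S1.2.

\subsection{Notations}

We write $\Frob_w$ for a geometric Frobenius, $c\in G_{F^+}$ for a complex conjugation, and $\delta_{F/F^+}$ for the quadratic character of $F/F^+$. We normalize $r_\iota(\pi)$ so that $\rho^c\cong\rho^\vee(1-n)$. We use local-global compatibility at all finite places \cite{HT,TY,Shi1,Car}.

There is a perfect pairing on $\rho$ satisfying
\[
\langle\rho(g)x,\rho(cgc)y\rangle=\varepsilon_p^{1-n}(g)\langle x,y\rangle,
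\]
where $\varepsilon_p$ is the cyclotomic character. It is symmetric because $\rho$ is irreducible of odd dimension. Let $A^\dagger$ denote the adjoint of $A\in\End(\rho)$. Then $c$ acts on $\ad\rho$ by $A\mapsto-A^\dagger$, and $\ad\rho=\ad^0\rho\oplus\delta_{F/F^+}$. A strongly irreducible representation has no non-trivial self-twist. Hence this action does not change if $\rho$ is replaced by another polarized twist of itself.

If $w\nmid p$ and $V$ is unramified at $w$, restriction to inertia gives
\[
N_w:H^1(F_w,V(1))\to\Hom(\Z_p(1),V(1))^{\Frob_w}=V^{\Frob_w}.
\]
This map is surjective with kernel $H^1_f(F_w,V(1))$.

For a field $L$, let $D(L)$ be the bounded constructible derived category of $\Lambda$-sheaves on $\mathrm{Spec}\,L$ \cite{BS}. It is idempotent complete, and its heart is the category of continuous representations of $G_L$. For a variety $V/L$, we regard $R\Gamma(V,\cF):=R\Gamma(V_{\overline L},\cF)$ as an object of $D(L)$, and write $H^i(V,\cF)$ for its cohomology.

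\section{Preliminaries on Galois representations coming from geometry}

Let $L$ be a number field. The representations of $G_L$ coming from geometry are stable under sums, subquotients, tensor products, restriction and induction. They are de Rham above $p$ \cite{Bei}, and they include all de Rham characters \cite[Chapter I]{Sch}. They are therefore stable under duals, since $V^\vee\cong\wedge^{\dim V-1}V\otimes(\det V)^{-1}$.

Suppose that $V$ comes from geometry. We say that $x\in H^1(L,V)$ comes from geometry if the corresponding extension of $\Lambda$ by $V$ does. By the properties above, these classes form a subspace. It is preserved by maps between such $V$, by restriction and by corestriction. If $V_1,V_2$ come from geometry, then an extension of $V_1$ by $V_2$ comes from geometry if and only if its class in $H^1(L,\Hom(V_1,V_2))$ does.

\begin{lem}\label{ghost}
Let $M\in D(L)$ have cohomology $H^d,H^{d+1}$ in degrees $d,d+1$ only. Let $\theta\in\End(M)$ vanish on cohomology. Then $\theta$ factors as
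\[
M\xrightarrow{\ b\ }H^{d+1}[-d-1]\xrightarrow{\ x\ }H^d[-d]\xrightarrow{\ a\ }M
\]
for a unique $x\in\Ext^1(H^{d+1},H^d)$, where $a,b$ are the truncation maps. Moreover, $H^d(\Cone\theta)$ is an extension of $H^{d+1}$ by $H^d$ of class $\pm x$.
\end{lem}

\begin{proof}
A map $M\to H^{d+1}[-d-1]$ is determined by its effect on $H^{d+1}$, so $b\theta=0$. Hence $\theta=a\theta'$, and $\theta'$ is unique because $\Hom(M,H^{d+1}[-d-2])=0$. Since $\theta$ vanishes on $H^d$, we have $\theta'a=0$. Hence $\theta'=xb$, and $x$ is unique because $\Hom(H^d[-d+1],H^d[-d])=0$. By the five lemma, the maps $\Cone(x)\leftarrow\Cone(xb)\to\Cone(axb)$ are isomorphisms on $H^d$.
\end{proof}

\begin{prop}\label{cone}
Let $W$ be a smooth quasi-projective variety over $L$, and let $p_1,p_2:W_1\to W$ be finite \'etale. Let $\lambda,a\in\Lambda$, and put $\theta:=\lambda\,p_{2*}p_1^*-a\in\End R\Gamma(W,\Lambda)$.

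1 \ The cohomology of $\Cone\theta$ comes from geometry.

2 \ Let $w\mid p$. Suppose that $W_{L_w}$ is the generic fibre of $\mathcal{W}\setminus\mathcal{D}$, where $\mathcal{W}$ and its divisor $\mathcal{D}$ are smooth and projective over $\cO_{L_w}$. Suppose that $p_1,p_2$ extend to finite \'etale maps $\mathcal{W}_1\to\mathcal{W}$ with $p_1^{-1}\mathcal{D}=p_2^{-1}\mathcal{D}$. Then the cohomology of $\Cone\theta$ is crystalline at $w$.
\end{prop}

\begin{proof}
1 \ Choose a finite \'etale cover $g:W'\to W$ which splits $p_2$. Then $g^*\theta=\sum_i a_if_i^*$ for some $a_i\in\Lambda$ and some morphisms $f_i:W'\to W$. The trace splits $g^*$, so $\Cone\theta$ is a direct summand of $\Cone(g^*\theta)$.

We now use Nori's cellular filtrations \cite[\S2.5 and \S9.2]{HMS}. By Jouanolou's trick, there is an affine space bundle $V\to W$ with $V$ affine. Apply the same trick to the fibre product over $W'$ of the bundles $f_i^*V$. This gives an affine $V'\to W'$ with the same cohomology as $W'$, together with lifts $f_i:V'\to V$.

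By the basic lemma of Beilinson and Nori, $V'$ has a filtration by closed $L$-subvarieties $V'_k$ of dimension at most $k$ such that $H^j(V'_k,V'_{k-1})=0$ for $j\ne k$. The variety $V$ has such a filtration with $f_i(V_k')\subset V_k$ for all $i,k$. The complex with terms $H^k(V_k,V_{k-1})$ represents $R\Gamma(V,\Lambda)$, functorially for filtered maps \cite[\S3.1]{BBD}, and likewise for $V'$. Hence $\Cone(g^*\theta)$ is represented by a complex with terms $H^k(V'_k,V'_{k-1})\oplus H^{k+1}(V_{k+1},V_k)$. Its cohomology groups are subquotients of these terms.

2 \ By Poincar\'e duality, it suffices to treat $\theta^t=\lambda\,p_{1*}p_2^*-a$ on $R\Gamma_c(W,\Lambda)$. Choose a finite \'etale cover $g:(\mathcal{W}',\mathcal{D}')\to(\mathcal{W},\mathcal{D})$ which splits $p_1$. As in 1, $\Cone\theta^t$ is a direct summand of $\Cone(\sum a_if_i^*)$ for some maps of pairs $f_i:(\mathcal{W}',\mathcal{D}')\to(\mathcal{W},\mathcal{D})$.

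This cone is the total complex of a square. The vertices are the cohomology complexes of the generic fibres of the smooth projective schemes $\mathcal{W},\mathcal{D},\mathcal{W}',\mathcal{D}'$. The arrows are linear combinations of pullbacks by morphisms over $\cO_{L_w}$. The crystalline comparison map is a Galois equivariant quasi-isomorphism which is functorial on the level of complexes \cite{Bei}. After tensoring with $B_{\mathrm{cris}}$, it identifies our total complex with the corresponding total complex in crystalline cohomology. Hence the cohomology of the cone is crystalline.
\end{proof}

\section{Preliminaries on unitary Shimura varieties}

\subsection{Cohomology}

We call a rational prime \emph{split} if all places of $F^+$ above it split in $F$. In \S3 and \S4, we assume conditions 1 and 2 of \S1.2 together with the following. These will be arranged by base change in \S5.

\begin{itemize}
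\item $F=F_0F^+$ for an imaginary quadratic field $F_0$, and $F^+\neq\Q$.
\item Every prime which ramifies in $F$ is split.
\item $\pi_w$ has a non-zero Iwahori-fixed vector for every finite place $w$.
\item The primes $2$ and $p$, and the primes below the ramified places of $\pi$, split in $F_0$.
\end{itemize}

Fix $\tau:F\hookrightarrow\mathbb{C}$, and let $\Phi$ be the set of embeddings which agree with $\tau$ on $F_0$. Let $G/\Q$ be the unitary similitude group of an $n$-dimensional Hermitian space as in \cite[\S5.1]{Shi1}. It is quasi-split at all finite places, and has signature $(1,n-1)$ at $\tau$ and $(0,n)$ on $\Phi\setminus\{\tau\}$. Its Shimura varieties are smooth and projective over $F$, of dimension $d:=n-1$. They carry a universal abelian scheme $\cA$.

For a split prime $\ell$, we have $G(\Q_\ell)=\Q_\ell^\times\times\prod_w\GL_n(F_w)$, with one place $w$ above each $v\mid\ell$ of $F^+$. Let $S$ be a finite set of split primes which contains $2$, $p$ and the primes at which $F$ or $\pi$ ramifies. We define $K=\prod K_\ell$ as follows. For $\ell\notin S$, the group $K_\ell$ is hyperspecial. For $\ell\in S$, we put $K_\ell:=\Z_\ell^\times\times\prod_wK_w$, where $K_w=\GL_n(\cO_{F_w})$ if $\pi_w$ is unramified and $K_w$ is an Iwahori subgroup otherwise.

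Let $X$ be the Shimura variety of level $K$, taken as a stack. Concretely, its cohomology complex is the $K/K'$-invariant summand of the one at level $K'$, where $K'$ is a neat normal subgroup which differs from $K$ at one auxiliary prime. This summand does not depend on $K'$. In each argument below, we choose the auxiliary prime to be different from the finitely many primes involved, and treat $X$ as a scheme.

Let $\TT^S$ be the spherical Hecke algebra over $\Lambda$ away from $S$. We call a place $v\nmid p$ of $F^+$ \emph{good} if its residue characteristic splits in $F_0$ and $\pi$ is unramified above $v$. For a good place $v=ww^c$, let $\cH_v$ be the spherical Hecke algebra of the factor $\GL_n(F_w)\subset G(\Q_\ell)$.

\begin{thm}[Shin]\label{shin}
After enlarging $S$, there are an irreducible algebraic representation of $G$, with associated pure lisse sheaf $\cF$ on $X$, and a maximal ideal $\m\subset\TT^S$ with the following properties.

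1 \ $H^i(X,\cF)_\m=0$ for $i\ne d$.

2 \ $H:=H^d(X,\cF)_\m$ is non-zero. Its semisimplification is a multiple of a twist of $\rho$.

3 \ $\TT^S$ and the central subgroup $\mathbb{A}_{F_0,f}^\times$ act on $H$ by characters. For a good place $v=ww^c$, the algebra $\cH_v$ acts on $H$ by the character attached to $\pi_w$.

The localization does not change if finitely many split primes are added to $S$.
\end{thm}

\begin{proof}
This is Case ST of \cite[Theorem 6.4, Corollaries 6.5 and 6.8]{Shi1}, with the auxiliary characters supplied by \cite[\S7.1]{Shi1}. The Hecke action is semisimple by Matsushima's formula. By \cite[Theorem A.1]{Shi2} and strong multiplicity one, every contributing automorphic representation has the component $\pi_w$ at each place $w$ above a split prime. For $\ell\in S$, its component on the factor $\Q_\ell^\times$ is a character. We make these characters unramified by twisting by a Dirichlet character of the similitude factor.
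\end{proof}

The sheaf $\cF$ is a direct summand of $R^k\alpha_*\Lambda(t)$ for some $k,t$, where $\alpha:\cA^k\to X$ is the structure map. The Hecke operators prime to $p$ act on it through quasi-isogenies of degree prime to $p$ (see \cite[\S III.2]{HT} and \cite[\S2]{TY}).

\subsection{Integral models}

\begin{thm}\label{models}
Let $w$ be a place of $F$ above a place $v$ of $F^+$ and a prime $\ell$.

1 \ If $\ell\notin S$, then $X$ has a smooth projective model over $\cO_{F_w}$. The scheme $\cA$ extends to it. The Hecke correspondences prime to $\ell$ extend to finite \'etale correspondences.

2 \ If $\ell$ splits in $F_0$, then $X$ has a projective model $\cX$ over $\cO_{F_w}$ to which $\cA$ extends. The Hecke correspondences prime to $\ell$, and those in $\cH_{v'}$ for $v'\ne v$, extend to finite \'etale correspondences. Put $u:=w|_{F_0}$. The group $\cG:=\cA[w^\infty]$ is a one-dimensional divisible $\cO_{F_w}$-module of height $n$, and $\cA[w'^\infty]$ is \'etale for the other places $w'\mid u$. Moreover:

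(a) \ If $K_w$ is maximal, then $\cX$ is smooth. Its completion at a geometric closed point is the universal deformation space of $\cG$. The ordinary locus, where the connected part $\cG^0$ has height one, is dense in the special fibre.

(b) \ If $K_w$ is an Iwahori subgroup, then $\cX$ is strictly semistable. Its special fibre is a union of smooth divisors $Y_1,\dots,Y_n$. If $\ell\ne p$, the intersections $Y_I$ satisfy $H^j(Y_I,\cF)_\m=0$ for $j\ne\dim Y_I$.

3 \ If $\ell\in S$ does not split in $F_0$, then $X$ has a smooth projective model over the integers of a finite extension of $F_w$. A twist of $\cF$ by a Galois character extends to a lisse sheaf on it. The Hecke correspondences prime to $\ell$ extend to finite \'etale correspondences, compatibly with this sheaf.
\end{thm}

\begin{proof}
For 1, see \cite[\S5]{Kot} and \cite[\S5.3.3]{Lan}. For 2 and (a), see \cite[\S III.4]{HT} and \cite[\S5.2]{Shi1}. The statement (b) is due to Taylor--Yoshida \cite[\S3 and \S4]{TY}. For the present group, see \cite[\S7.2]{Shi1} and \cite{BLGGT}.

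We reduce 3 to the construction in 2(a). Here $\ell$ is split, $\ell\ne p$, and $\pi$ is unramified above $\ell$. Choose a set $\Omega\ni w$ containing one place of $F$ above each $\ell$-adic place of $F^+$. Choose an embedding of $\overline\Q\subset\mathbb{C}$ into $\overline\Q_\ell$ under which $\tau$ induces $w$. Let $\Phi'\ni\tau$ be the CM type of the embeddings which induce places in $\Omega$.

Let $h$ be our Shimura datum. Let $h'$ be the PEL datum for $G$ with signature $(1,n-1)$ at $\tau$ and $(0,n)$ on $\Phi'\setminus\{\tau\}$. For $h'$, the group $\cA[w^\infty]$ is one-dimensional and $\cA[w'^\infty]$ is \'etale for $w'\in\Omega\setminus\{w\}$. This is the only use of $F_0$ in the construction of the smooth model in 2(a); compare \cite[\S4]{RSZ}. So the statement holds for $h'$.

We have $h'=hh_Z$, where $h_Z$ takes values in the centre $Z$ of $G$. Multiplication gives a morphism of canonical models
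\[
\mathrm{Sh}(G,h)\times\mathrm{Sh}(Z,h_Z)\to\mathrm{Sh}(G,h')
\]
over the compositum of the reflex fields \cite[\S5]{Del}. Thus the two towers differ by the twist by a Galois character with values in $Z(\Q)\backslash Z(\mathbb{A}_f)$. After a finite extension, this character takes values in $Z(\mathbb{A}_f)\cap K'$. The two varieties and their Hecke correspondences then become isomorphic, and the two sheaves $\cF$ differ by a Galois character.
\end{proof}

\section{Flach classes}

\subsection{Construction}

Let $\omega:=\Omega^d_{X/F}$, and let $\pr:P\to X$ be the complement of its zero section. The transition maps of the tower of Shimura varieties are \'etale. Hence the torsors $P$ form a $G(\mathbb{A}_f)$-equivariant tower, and the commutative algebra $\TT$ generated by $\TT^S$ and the $\cH_v$ acts on $R\Gamma(P,\cF)\in D(F)$.

The complex $R\pr_*\Lambda$ has cohomology sheaves $\Lambda$ and $\Lambda(-1)$, in degrees $0$ and $1$. The resulting Gysin sequence is Hecke equivariant. By Theorem \ref{shin}, it gives
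\[
\pr^*:H\xrightarrow{\sim}H^d(P,\cF)_\m,\qquad \pr_*:H^{d+1}(P,\cF)_\m\xrightarrow{\sim}H(-1),
\]
and the other localized groups vanish.

The endomorphisms of $R\Gamma(P,\cF)$ which vanish on cohomology form a nilpotent ideal. So the projector onto the $\m$-part lifts uniquely to an idempotent $e$ in the image of $\TT^S$. By uniqueness, $e$ does not change when $S$ is enlarged. Put $M:=eR\Gamma(P,\cF)$, and let $a:\TT\to\Lambda$ be the character by which $\TT$ acts on $H$.

\begin{dfn}
For $T\in\TT$, let $c(T)\in\Ext^1_{G_F}(H(-1),H)=H^1(F,\End(H)(1))$ be the class attached to $T-a(T)\in\End(M)$ by Lemma \ref{ghost}.
\end{dfn}

By Lemma \ref{ghost}, the product of two endomorphisms of $M$ which vanish on cohomology is zero. Therefore $c$ is a $\Lambda$-linear derivation:
\begin{equation}\label{der}
c(TT')=a(T)c(T')+a(T')c(T).
\end{equation}

\begin{prop}\label{geom}
For $T\in\TT$, the class $c(T)$ comes from geometry. It lies in $H^1_f$ at every $w\mid p$ at which $\pi_w$ is unramified.
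\end{prop}

\begin{proof}
We may assume that $T$ is a double coset. Put $W:=P\times_X\cA^k$. Multiply the quasi-isogeny attached to $T$ by an integer prime to $p$ so that it becomes an isogeny. This gives a finite \'etale correspondence $T_W$ on $W$.

Multiplication by $2$ on $\cA^k$ acts on the sheaves $R^j\alpha_*\Lambda$ by distinct scalars. It therefore splits $R\alpha_*\Lambda$ canonically into its cohomology sheaves, compatibly with isogenies and base change. Consequently a shift and twist of $M$ is a direct summand of $R\Gamma(W,\Lambda)$, cut out by an idempotent commuting with $T_W$. On this summand, $T$ is a scalar multiple of $T_W$. The first assertion follows from Lemma \ref{ghost} and 1 of Proposition \ref{cone}.

For the second assertion, take the smooth model of 2(a) of Theorem \ref{models}. Compactify $P$ to $\mathbb{P}(\cO\oplus\Omega^d_{\cX/\cO_{F_w}})$ by adding two sections. Since $T$ is prime to $p$, the correspondence $T_W$ extends to a finite \'etale correspondence preserving these sections. Now apply 2 of Proposition \ref{cone}.
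\end{proof}

\subsection{The residue of a correspondence}

This subsection is purely local. Let $L$ be a finite extension of $\Q_\ell$, with $\ell\ne p$. Let $\cO$ be its ring of integers, $\varpi$ a uniformizer and $k$ the residue field. On an $\cO$-scheme, let $j$ and $i$ denote the inclusions of the generic and special fibres.

Let $M_1,M_2$ be complexes on a smooth $\cO$-scheme, where $M_2$ has lisse cohomology sheaves. The \emph{residue} of a morphism $\theta:j^*M_1\to j^*M_2$ is the composite
\[
\res\theta:\ M_1\to Rj_*j^*M_2=M_2\otimes Rj_*\Lambda\to i_*i^*M_2(-1)[-1].
\]
It vanishes if $\theta$ extends over $\cO$. It commutes with composition by morphisms defined over $\cO$, and with smooth proper direct images. On $\mathrm{Spec}\,\cO$, the residue of a class $x\in H^1(L,V(1))$ with $V$ unramified is its monodromy, up to sign.

We consider the following objects.

\begin{itemize}
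\item $\cX$ is a smooth projective $\cO$-scheme, with a line bundle $\omega$ and a lisse sheaf $\cF$.
\item $\cY$ is a flat $\cO$-scheme with maps $p_1,p_2:\cY\to\cX$. The map $p_2$ is finite, and is \'etale on the generic fibre.
\item $\beta:p_1^*\cF\cong p_2^*\cF$ is an isomorphism on $\cY$.
\item $\phi:p_1^*\omega\cong p_2^*\omega$ is an isomorphism on the generic fibre $\cY_L$ only.
\end{itemize}

These define an operator $T=p_{2*}p_1^*$ on $R\Gamma(\cX_L,\cF)$ and on $R\Gamma(P_L,\cF)$, where $P$ is the $\mathbb{G}_m$-torsor of $\omega$. Both complexes extend over $\cO$ with lisse cohomology, by smooth and proper base change.

Let $x$ be a geometric generic point of $\cX_k$. Its strictly henselian local ring $R$ on $\cX$ is a discrete valuation ring with uniformizer $\varpi$. We have $\cY\times_{p_2,\cX}\mathrm{Spec}\,R=\coprod_y\mathrm{Spec}\,R_y$, where $y$ runs through the geometric points above $x$ and each $R_y$ is finite free over $R$. After choosing bases over $R_y$, the map $\phi$ is an element $\phi_y\in R_y[1/\varpi]^\times$. We put
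\[
\deg(y):=\mathrm{rank}_RR_y,\qquad m(y):=\mathrm{ord}_\varpi\,\mathrm{Nm}_{R_y/R}(\phi_y).
\]

Let $f$ be any $\Lambda$-valued function of $y$ which depends only on the underlying point of $\cY$. The scheme $\cX_k$ is normal, so $\cF|_{\cX_k}$ is the direct image of its restriction to the generic points. Hence there is a unique morphism $\mathrm{tr}_f:p_{2*}p_1^*\cF\to\cF$ on $\cX_k$ whose stalk at each $x$ is
\[
(s_y)_y\longmapsto\sum_y f(y)\beta(s_y).
\]
Let $[\cY,f]:=\mathrm{tr}_f\circ p_1^*$ be the resulting endomorphism of $H^*(\cX_k,\cF)=H^*(\cX_L,\cF)$.

\begin{prop}\label{residue}
1 \ $T$ acts on $H^*(\cX_L,\cF)$ as $[\cY,\deg]$.

2 \ The map $H^{r+1}(P_L,\cF)\to H^r(P_L,\cF)(-1)$ induced by $\res T$ is $\pm\,\pr^*\circ[\cY,m]\circ\pr_*$. The sign depends only on $r$.
\end{prop}

\begin{proof}
1 \ The trace on the generic fibre extends to a map $p_{2*}p_1^*\cF\to j_*j^*\cF=\cF$ on $\cX$. Its stalk at $x$ is that of $\mathrm{tr}_{\deg}$.

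2 \ Put $\cK:=R\pr_*\Lambda\otimes\cF$ on $\cX$. Its cohomology sheaves are $\cF$ and $\cF(-1)$, in degrees $0$ and $1$. The operator $T$ is the composite of two maps. The first is $p_1^*$, which is defined over $\cO$. The second is induced by the morphism $t:j^*p_{2*}p_1^*\cK\to j^*\cK$ given by $\phi$, $\beta$ and the trace. So it suffices to compute
\[
\res t:\ p_{2*}p_1^*\cK\longrightarrow i_*i^*\cK(-1)[-1].
\]

Since $p_2$ is finite, the source lies in degrees at most $1$. The target lies in degrees at least $1$. Thus $\res t$ factors through the map on the cohomology sheaves in degree $1$, and is determined by it. This is a morphism $p_{2*}p_1^*\cF(-1)\to\cF(-1)$ on $\cX_k$. We must show that it is $\pm\mathrm{tr}_m$, and we may check this on the stalk at $x$.

Over $R$ and $R_y$, we trivialize $\cF$ and the two line bundles. Let $z$ and $z'$ be the resulting coordinates on $P$ and $p_1^*P$. Write $\kappa$ for the Kummer class. The classes $1$ and $\kappa(z)$ split $R\pr_*\Lambda$ over $R$, and the classes $1$ and $\kappa(z')$ split its pullback by $p_1$ over $R_y$. Under $\phi$ we have $z=\phi_yz'$. The trace of a Kummer class is the Kummer class of the norm, so on the summand indexed by $y$ we get
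\[
t(\kappa(z'))=\deg(y)\,\kappa(z)-\kappa(\mathrm{Nm}_{R_y/R}\,\phi_y).
\]
The first term extends over $R$. The residue of the second is $\pm m(y)$, with a universal sign.
\end{proof}

\subsection{The derivative of the Eichler--Shimura relation}

Let $v$ be a good place and let $w$ be either place of $F$ above it. Put $\cO:=\cO_{F_w}$, with uniformizer $\varpi$ and residue field $k$ of order $q=\ell^f$. We use the smooth model $\cX$ and the notations of 2 of Theorem \ref{models}.

Let $C\subset\cG[\varpi]$ be a finite flat $\cO$-submodule. It defines an abelian scheme $\cA_C$, related to $\cA$ by an $\ell$-power quasi-isogeny which preserves the polarization. Namely, $\cA_C[u^\infty]=\cA[u^\infty]/C$, and the $u^c$-part is its Cartier dual. Let $T_i\in\cH_v$ be the correspondence classifying the submodules $C$ of order $q^i$, with $p_2(\cA,C)=\cA$ and $p_1(\cA,C)=\cA_C$.

The Satake isomorphism identifies $\cH_v$ with $\Lambda[x_1^{\pm1},\dots,x_n^{\pm1}]^{\mathfrak{S}_n}$ so that $q^{i(i-1)/2}T_i$ is the elementary symmetric function $e_i$. Put
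\[
Q_w(t):=\sum_{i=0}^n(-1)^ie_it^{n-i}.
\]
Let $\cH_v'$ be the ring of invariants under the stabilizer of $x_1$ in $\mathfrak{S}_n$. Then $\cH_v'=\cH_v[t]/Q_w(t)$, with $t=x_1$. We have a derivation
\[
D_w:=n\,x_1\frac{\partial}{\partial x_1}-\sum_{i=1}^nx_i\frac{\partial}{\partial x_i}:\ \cH_v\to\cH_v'.
\]

Let $z_w$ be the central Hecke operator $\cA\mapsto\cA/\cA[(u^c)^f]$. It is an automorphism of $\cX$. By 3 of Theorem \ref{shin}, it acts on $H$ by a scalar. The central character of a cohomological automorphic representation is algebraic. Hence there is a character $\psi$ of $G_F$ such that this scalar is $\psi(\Frob_w)$ for all $w$ as above. We put $H':=H\otimes\psi^{-1}$, and let $\varphi_w$ be the action of $\Frob_w$ on $H'$.

\begin{thm}\label{ES}
1 \ We have $Q_w(\varphi_w)=0$ on $H'$. Thus $a$ extends to a homomorphism $\ev_w:\cH_v'\to\End(H')$ with $\ev_w(x_1)=\varphi_w$.

2 \ For $T\in\cH_v$, we have $N_w(c(T))=\epsilon\,\ev_w(D_wT)$. The sign $\epsilon$ depends only on $n$.
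\end{thm}

The first statement is the usual congruence relation (cf.\ \cite{Wed}). We obtain it in the course of proving the second.

\begin{proof}
Let $\cY_i$ be the closure of the correspondence $T_i$ in the projective $\cX$-scheme of finite flat $\cO$-submodules of $\cG[\varpi]$. Since $\cG$ is one-dimensional, there are only finitely many such submodules over an algebraically closed field. So $p_2:\cY_i\to\cX$ is finite. The map $p_1$ extends to $\cY_i$, and the quasi-isogeny gives $\beta$. We are therefore in the situation of \S4.2, with $\omega=\Omega^d_{\cX/\cO}$.

\emph{Step 1: the degrees.} A geometric generic point $x$ of $\cX_k$ is ordinary. Over an algebraic closure of $R[1/\varpi]$, the group $\cG[\varpi]$ is a $k$-vector space of dimension $n$, and $\cG^0[\varpi]$ is a line in it. Consider an $i$-dimensional subspace. Its specialization is determined by its intersection with this line and by its image in $\cG^{\text{\'et}}[\varpi]$. Hence the points $y$ of $\cY_i$ above $x$ are of two types.

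\begin{itemize}
\item Type $h(y)=0$. Here $C$ is an \'etale submodule of rank $i$ over $k$, and $\deg(y)=q^i$.
\item Type $h(y)=1$. Here $C=\cG^0[\varpi]\times C'$ with $C'$ \'etale of rank $i-1$, and $\deg(y)=1$.
\end{itemize}

Put $B_i:=[\cY_i,1-h]$. Then $B_0=1$ and $B_n=0$.

\emph{Step 2: Frobenius.} The kernel of the $q$-Frobenius of $\cA[u^\infty]$ is $\cG^0[\varpi]$ on the ordinary locus. The Frobenius isogeny multiplies the polarization by $q$. Hence on this locus the map $\cA\mapsto\cA_{\cG^0[\varpi]}$ equals $z_w^{-1}\circ\mathrm{Fr}_q$, compatibly with $\cF$. Pullback by $\mathrm{Fr}_q$ is the geometric Frobenius. So pullback by $z_w^{-1}\circ\mathrm{Fr}_q$ acts on $H$ as $\varphi_w$.

Let $Z$ be the normalization of the closure of the points of type $0$ in $(\cY_{i-1})_k$. The rule $C'\mapsto\cG^0[\varpi]+C'$ defines a map from the generic points of $Z$ to $(\cY_i)_k$ over $\cX_k$. It extends to $Z$, because $Z$ is normal and $p_2$ is finite. It gives a bijection onto the points of type $1$ above each $x$, and it changes $p_1$ into $z_w^{-1}\circ\mathrm{Fr}_q\circ p_1$. Computing both operators on $Z$, we obtain $[\cY_i,h]=B_{i-1}\varphi_w$ on $H$.

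By 1 of Proposition \ref{residue}, it follows that $T_i=q^iB_i+B_{i-1}\varphi_w$ on $H$. Putting $b_i:=q^{i(i+1)/2}B_i$, this becomes
\begin{equation}\label{rec}
a(e_i)=b_i+b_{i-1}\varphi_w\quad(1\le i\le n),\qquad b_0=1,\quad b_n=0.
\end{equation}
By induction, each $b_i$ preserves $H$ and is a polynomial in $\varphi_w$. Eliminating the $b_i$ gives $Q_w(\varphi_w)=0$, which proves 1. The elements $e_i(x_2,\dots,x_n)$ satisfy the same recursion, so $b_i=\ev_w(e_i(x_2,\dots,x_n))$.

\emph{Step 3: the valuations of $\phi$.} We claim that
\begin{equation}\label{val}
m(y)=\deg(y)\,(n\,h(y)-i).
\end{equation}
It suffices to show that $\phi$ is $\varpi^{nh-i}$ times a unit near each ordinary closed point of $\cY_i$ of type $h$. We may check this after completion.

The group $\cG^0$ has a unique deformation, the Lubin--Tate group $\mathrm{LT}$. Let $\mathsf{T}\cong\cO^{n-1}$ be the Tate module of $\cG^{\text{\'et}}$. The class $s$ of the connected-\'etale extension identifies the deformation space of $\cG$ with
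\[
\Hom_\cO(\mathsf{T},\mathrm{LT})\cong\mathrm{LT}^{n-1}
\]
(see \cite[\S4]{Dri}). Write $\mathsf{T}'$ and $s'$ for the same objects for $\cG/C$. The isogeny $g:\cG\to\cG/C$ induces $g^0$ on the connected parts, which is $\varpi^h$ times an isomorphism. It also induces $g^{\text{\'et}}:\mathsf{T}\to\mathsf{T}'$, whose cokernel has length $i-h$. By functoriality of the extension class,
\[
s'\circ g^{\text{\'et}}=g^0\circ s
\]
on the completion of $\cY_i$.

Let $\eta,\eta'$ be translation invariant generators of the top differential forms on the two deformation spaces. Pull back an invariant top form on $\Hom_\cO(\mathsf{T},\mathrm{LT})$ by the two sides of this identity. We get
\[
\varpi^{i-h}\,p_1^*\eta'=(\text{unit})\cdot\varpi^{(n-1)h}\,p_2^*\eta.
\]
This proves (\ref{val}).

\emph{Step 4.} After adding $\ell$ to $S$, the idempotent $e$ is a combination of Hecke operators prime to $\ell$. So it is defined over $\cO$, and the residue of $e(T_i-a(T_i))$ is $e\res T_i$. By the factorization in Lemma \ref{ghost}, the map $H^{d+1}(M)\to H^d(M)(-1)$ induced by this residue is $\pm N_w(c(T_i))$. Now 2 of Proposition \ref{residue} and (\ref{val}) give
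\[
N_w(c(T_i))=\epsilon\,\big(nB_{i-1}\varphi_w-i\,a(T_i)\big).
\]
Multiplying by $q^{i(i-1)/2}$, we get
\begin{equation}\label{Nei}
N_w(c(e_i))=\epsilon\,\big(n\,\varphi_wb_{i-1}-i\,a(e_i)\big)=\epsilon\,\ev_w(D_we_i).
\end{equation}
By (\ref{der}), both sides of the formula in 2 are derivations in $T$. Since $\cH_v=\Lambda[e_1,\dots,e_n,e_n^{-1}]$, they are equal.
\end{proof}

\subsection{The other places}

\begin{prop}\label{other}
Let $v$ be a good place and $T\in\cH_v$. Let $w\nmid p$ be a finite place of $F$ not above $v$. Then $c(T)|_{G_{F_w}}=0$.
\end{prop}

\begin{proof}
Restriction to a finite extension of $F_w$ is injective on $H^1$. Twisting $\cF$ by a Galois character does not change $c(T)$. By Theorem \ref{models}, we may therefore assume that $X$ has a smooth or strictly semistable projective model $\cX$, on which $\cF$ is lisse and pure and $T$ is a combination of finite \'etale correspondences. The relative dualizing sheaf of $\cX$ is a line bundle extending $\omega$. It is preserved by \'etale correspondences. So $P$ extends as well, together with the action of $T$.

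Let $\cE:=H^d(\Cone(T-a(T):M\to M))$. By Lemma \ref{ghost}, we must show that
\[
0\to H\to\cE\to H(-1)\to0
\]
splits. If $\cX$ is smooth, then $T-a(T)$ is defined over $\cO_{F_w}$ on the whole of $R\Gamma(P,\cF)$. Its cone has unramified cohomology, and $\cE$ is a direct summand of this cohomology. Since $H$ and $H(-1)$ have different weights, $\cE$ splits.

Now suppose that we are in case 2(b) of Theorem \ref{models}. We have
\[
R\Gamma(P,\cF)=R\Gamma(\cX_{\overline k},R\Psi\Lambda\otimes\cF\otimes R\pr_*\Lambda).
\]
The monodromy filtration on the nearby cycles is compatible with \'etale correspondences. Its graded pieces are
\[
\gr_rR\Psi\Lambda=\bigoplus_{\substack{s,t\ge0\\ s-t=r}}\ \bigoplus_{|I|=s+t+1}\Lambda_{Y_I}(-s)[-s-t]
\]
(see \cite[\S2]{Sai}). Hence the Hecke operators act in the filtered derived category, and we can form $M$ and the cone there.

By 2(b) of Theorem \ref{models}, the $\m$-part of the cohomology of $\gr_rR\Psi\Lambda\otimes\cF$ lies in degree $d$. It is therefore equal to $\gr_rH$. It is pure of weight $w_0+r$, where $w_0$ is independent of $r$. By the Gysin sequence, $\gr_rM$ has cohomology $\gr_rH$ and $\gr_rH(-1)$, on which $T$ acts by $a(T)$.

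The cohomology of the cone has dimension $4\dim H$, and so does the total cohomology of its graded pieces. So the spectral sequence of the filtered cone degenerates. We obtain a filtration on $\cE$ with exact sequences
\[
0\to\gr_rH\to\gr_r\cE\to\gr_rH(-1)\to0 .
\]
Each $\gr_r\cE$ is unramified, because $\gr_rM$ and the action of $T$ on it are defined on the special fibre. Thus inertia acts unipotently on $\cE$, and its logarithm $N$ satisfies $N\Fil_r\cE\subset\Fil_{r-1}\cE$.

Fix a Frobenius lift. Let $\cE_r$ be the sum of its generalized eigenspaces of weight $w_0+r+2$ in $\Fil_r\cE$. The weights of $\Fil_rH$ are at most $w_0+r$. Hence $\bigoplus_r\cE_r$ is a Frobenius-stable complement to $H$.

Since $N$ lowers weights by $2$, the space $N\cE_r$ lies in the part of weight $w_0+r$ of $\Fil_{r-1}\cE$. The quotient $\gr_{r-1}\cE$ has only the weights $w_0+r\pm1$. So this part lies in $\Fil_{r-2}\cE$, and is equal to $\cE_{r-2}$. The complement is therefore stable under $N$, and $\cE$ splits.
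\end{proof}

\subsection{Classes for the adjoint representation}

The polynomials $a(Q_w)$ are the characteristic polynomials of Frobenius on a representation $\rho_0$. It is $r_\iota(\pi)$ or $r_\iota(\pi^\vee)$, according to the convention for the Hecke action. In either case $\rho_0$ is strongly irreducible and $\rho_0^c\cong\rho_0^\vee(1-n)$. The semisimplicity argument in the next proof is due to Nekov\'a\v{r} \cite{Nek}.

\begin{lem}\label{ss}
The representation $\rho_0$ is a twist of $\rho$, and $H'$ is a direct sum of copies of $\rho_0$.
\end{lem}

\begin{proof}
The places above good places have density one. By 1 of Theorem \ref{ES} and Chebotarev's theorem, the characteristic polynomial of $\rho_0(g)$ annihilates $g$ on $H'$ for all $g\in G_F$. This identity extends to the Zariski closure $\mathbf{G}$ of the image of $G_F$ on $H'\oplus\rho_0$.

The semisimplification of $H'$ is a multiple of a twist $\rho_1$ of $\rho$. The Hodge--Tate weights of $\rho$ are distinct. By Sen's theorem, a dense open set of $g\in\mathbf{G}^0$ has distinct eigenvalues on $\rho_1$. So $\rho_1$ and $\rho_0$ have the same characteristic polynomials on $\mathbf{G}^0$. Strong irreducibility gives $\rho_1\cong\rho_0\otimes\chi$ for a character $\chi$ of $\mathbf{G}/\mathbf{G}^0$. Multiplication by $\chi(g)$ preserves the set of eigenvalues of $\rho_0(g)$.

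We show that $\chi=1$. Work in the reductive quotient of $\mathbf{G}$. Each component contains an element $g$ which normalizes a Borel pair. This element commutes with the sum $\lambda$ of the positive coroots. The eigenvalues of $\rho_0(g\lambda(t))$ are monomials in $t$. The largest exponent occurs exactly once, on the highest weight line. Taking $t$ generic gives $\chi(g)=1$. Hence $\rho_1\cong\rho_0$.

Let $\mathbf{U}$ be the unipotent radical of $\mathbf{G}$, and let $\mathbf{T}$ be a maximal torus. Take $t\in\mathbf{T}$ with distinct eigenvalues on $\rho_0$. If $u\in\mathbf{U}$ centralizes $\mathbf{T}$, then $tu$ is annihilated by a separable polynomial, so $u=1$. Thus $\mathbf{T}$ has no zero weight on $\mathrm{Lie}\,\mathbf{U}$.

On the other hand, every composition factor of $\mathrm{Lie}\,\mathbf{U}$ under $\mathbf{G}^0$ occurs in $\End(\rho_0)$. The centre of $\mathbf{G}^0/\mathbf{U}$ acts trivially there, so every such factor has a zero weight. Hence $\mathbf{U}=1$, and $H'$ is semisimple.
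\end{proof}

\begin{thm}\label{classes}
Let $v=ww^c$ be a good place, and let $A\in\Lambda[\rho(\Frob_w)]$ have trace zero. There is a class $y\in H^1(F^+,\ad^0\rho(1))$ with the following properties.

1 \ $y$ comes from geometry.

2 \ $N_w(y)=A$.

3 \ $y$ is locally trivial at every finite place not above $v$ or $p$.

4 \ $y$ lies in $H^1_f$ at every $p$-adic place at which $\pi$ is unramified.
\end{thm}

\begin{proof}
By Lemma \ref{ss} and \S1.5, we may identify $\ad\rho$ with $\ad\rho_0$ as $G_{F^+}$-modules. We may also write $H'=\rho_0\otimes\Lambda^s$. Apply $s^{-1}$ times the partial trace to $c(T)$, and then project to the trace zero part. This gives $c_0(T)\in H^1(F,\ad^0\rho(1))$. Put
\[
y(T):=\tfrac12\,\mathrm{cores}_{F/F^+}\,c_0(T)\qquad(T\in\cH_v).
\]
These classes satisfy 1, 3 and 4 by Propositions \ref{geom} and \ref{other}.

Take the decomposition group at $w^c$ to be the conjugate by $c$ of the one at $w$. The restriction of $y(T)$ to $F$ is the average of $c_0(T)$ and its conjugate. Hence
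\[
N_w(y(T))=\tfrac12\big(N_w(c_0(T))-N_{w^c}(c_0(T))^\dagger\big).
\]

We apply Theorem \ref{ES} at both $w$ and $w^c$. The two identifications of the unitary group at $v$ with $\GL_n$ differ by the inverse transpose. So the Satake variables for $w^c$ are $x_i'=q^{n-1}/x_i$, and therefore $D_{w^c}=-D_w$. The polarization gives
\[
\rho_0(\Frob_{w^c})=q^{n-1}\big(\rho_0(\Frob_w)^\dagger\big)^{-1},
\]
and therefore $\ev_{w^c}(x_1)=\ev_w(x_1)^\dagger$. It follows that $N_{w^c}(c_0(T))=-N_w(c_0(T))^\dagger$. Thus $N_w(y(T))=N_w(c_0(T))$.

By (\ref{rec}) and (\ref{Nei}), the operator $N_w(c(e_i))$ is given by a polynomial in $\varphi_w$ of degree exactly $i$. For $1\le i\le n-1$, these operators and the identity span $\Lambda[\varphi_w]$. So a linear combination of $y(e_1),\dots,y(e_{n-1})$ satisfies 2.
\end{proof}

\section{Applications}

We return to the situation of \S1.2, and drop the assumptions made at the beginning of \S3.

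\subsection{Adjoint Selmer groups}

\begin{thm}[Thorne]\label{thorne}
We have $H^1_f(F^+,\ad\rho)=H^1_f(F^+,\ad\rho(1))=0$.
\end{thm}

\begin{proof}
By \cite[Theorem A]{Tho1}, the first group vanishes if $\rho$ is irreducible on $G_{F(\zeta_{p^\infty})}$. This follows from strong irreducibility, because the derived group of the connected monodromy group acts irreducibly.

The two groups have the same dimension by Poitou--Tate duality, as recalled in the introduction of \cite{Tho1}. Indeed, the global invariants vanish. The $p$-adic places contribute $[F^+:\Q]\,n(n-1)/2$ to the Euler characteristic formula, and the infinite places contribute the negative of this.
\end{proof}

\begin{lem}\label{disc}
If $w\mid p$ and $\pi_w$ is square integrable, then $H^1_g(F_w,\ad^0\rho(1))=H^1_f(F_w,\ad^0\rho(1))$.
\end{lem}

\begin{proof}
By \cite[\S3]{BK}, the quotient has the same dimension as $D_{\mathrm{cris}}(\ad^0\rho)^{\varphi=1}$. This is the space of trace zero endomorphisms of the Weil--Deligne representation of $\rho$ at $w$. Its Frobenius semisimplification corresponds to a square integrable representation, so it has only scalar endomorphisms.
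\end{proof}

\subsection{The Fontaine--Mazur conjecture for extensions}

\begin{proof}[Proof of Theorem \ref{main}]
The scalar component of $x$ restricts to an element of $F^\times\otimes\Lambda$, by Kummer theory. The Kummer class of $b\ne1$ is realized, up to duality, in $H^1(\mathbb{G}_m,\{1,b\})$. So we may assume that $x\in H^1_g(F^+,\ad^0\rho(1))$. Let $\Sigma$ be the finite set of places of $F$ at which $x$ does not lie in $H^1_f$. It is stable under $c$, and all its elements satisfy (b).

We first make a base change. By \cite[Lemma 4.1.2]{CHT}, there is a solvable totally real extension $F_1^+/F^+$ with two properties. The places below $\Sigma$ split completely in it, and the base change of $\pi$ to $F_1:=FF_1^+$ has Iwahori-fixed vectors everywhere. Let $S_0$ consist of $2$, $p$, the primes which ramify in $F_1$, the primes below $\Sigma$, and the primes below the ramified places of $\pi$.

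Choose distinct primes $a_1,a_2,a_3\equiv-1\pmod{8\prod_{\ell\in S_0}\ell}$ such that
\[
a_2\equiv-1\ (\mathrm{mod}\ a_1),\qquad a_3\equiv-1\ (\mathrm{mod}\ a_2),\qquad a_3\equiv1\ (\mathrm{mod}\ a_1).
\]
Every prime in $S_0$ splits in each $\Q(\sqrt{-a_i})$. By quadratic reciprocity, $a_i$ splits in $\Q(\sqrt{-a_{i+1}})$, where the indices are taken modulo $3$. Put
\[
F':=F_1(\sqrt{-a_1},\sqrt{-a_2},\sqrt{-a_3}),\qquad F_0:=\Q(\sqrt{-a_1}).
\]
The base change of $\pi$ to $F'$ exists by \cite{AC}. It is cuspidal because $\rho$ is strongly irreducible. It satisfies the assumptions of \S3.1. The places in $\Sigma$ split completely in $F'$, and the places of $F'$ above them lie over good places of $F'^+$.

Let $x'$ be the restriction of $x$ to $F'^+$. For each of these good places $v'$, choose $w'\mid v'$. By (b), the operator $N_{w'}(x')$ is a polynomial in $\rho(\Frob_{w'})$ of trace zero. Let $y_{v'}$ be the class attached to it by Theorem \ref{classes}, and put $y:=\sum_{v'}y_{v'}$.

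The class $y$ comes from geometry, so $x'-y$ is de Rham above $p$. It lies in $H^1_f$ at all finite places not above $p$. It also lies in $H^1_f$ at the $p$-adic places where $\rho$ is potentially crystalline, because the base change of $\pi$ is unramified there. Corestriction preserves these conditions. By Lemma \ref{disc} at the remaining $p$-adic places of $F$, we obtain
\[
[F'^+:F^+]\,x-\mathrm{cores}_{F'^+/F^+}(y)\in H^1_f(F^+,\ad^0\rho(1)).
\]
This group is zero by Theorem \ref{thorne}. So the class $x$ comes from geometry.

Finally, $\rho$ itself comes from geometry. Over $F'$, Theorem \ref{shin} shows that a twist of $\rho$ by a character does. This character is de Rham, because $\rho$ and its twist are. We then induce from $F'$ to $F$. By \S2, it follows that $\cE_x$ comes from geometry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flach}]
For a finite set $\Sigma$ of places of $F^+$ prime to $p$, let $H^1_\Sigma$ denote the classes which lie in $H^1_f$ outside $\Sigma$. By Theorem \ref{thorne} and the Poitou--Tate sequence,
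\begin{equation}\label{PT}
H^1_\Sigma(F^+,\ad\rho(1))\xrightarrow{\ \sim\ }\bigoplus_{v\in\Sigma}H^1(F_v^+,\ad\rho(1))/H^1_f(F_v^+,\ad\rho(1)).
\end{equation}
Take $\Sigma$ to consist of the place below $w$. Then $N_w$ identifies the right hand side with the centralizer of $\rho(\Frob_w)$. This gives the existence and uniqueness of $c_{w,A}$. We have $N_{w^c}(c_{w,A})=-A^\dagger$, which is a polynomial in $\rho(\Frob_{w^c})$. So Theorem \ref{main} applies.
\end{proof}

\subsection{Symmetric powers}

\begin{proof}[Proof of Corollary \ref{sym}]
Put $U_i:=\Sym^{2i}r\otimes(\det r)^{-i}$. Choose $k$ with $2k\in\{j,j+1\}$, and put $n:=2k+1$. By \cite{NT2}, the representation $U_k(-k)$ is attached to a self-dual regular algebraic cuspidal automorphic representation of $\GL_n(\mathbb{A}_{F^+})$. Let $\pi$ be its base change to $F$, so that $\rho=U_k(-k)|_{G_F}$.

Since $\sigma$ is non-CM and regular, the Zariski closure of the image of $r$ contains $\mathrm{SL}_2$. Hence $\rho$ is strongly irreducible and $\pi$ is cuspidal. At a $p$-adic place, either $r$ is potentially crystalline, or $\sigma$ is a twist of the Steinberg representation. In the second case, so is $\pi$. Thus conditions 1, 2 and 3 of \S1.2 hold.

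We have $\End(U_k)=\bigoplus_{i=0}^{2k}U_i$. Let $(\ ,\ )$ be the invariant symmetric form on $U_k$. The transposition for this form acts on $U_i$ by $(-1)^i$. The polarization of $\rho$ is $\langle x,y\rangle=(x,cy)$. Therefore, as $G_{F^+}$-modules,
\[
\ad\rho=\bigoplus_{i=0}^{2k}U_i\otimes\delta_{F/F^+}^{\,i+1},
\]
and $V_j$ is a direct summand. By the assumption on $\Sigma$, the operator $\rho(\Frob_w)$ has distinct eigenvalues for every $w$ above $\Sigma$. The corollary now follows from Theorem \ref{main}.
\end{proof}

The dimension count in the example after Corollary \ref{sym} follows from (\ref{PT}). At an ordinary prime, the ratio of the Frobenius eigenvalues is not a root of unity, so the Frobenius invariants of $U_j$ have dimension one.

\end{document}
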